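\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{condition}{Condition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}

\title{Generative modeling of smoothed tensor trains in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an arbitrary distribution on $[n]^d$ of tensor train rank $r$ becomes efficiently learnable from independent samples once its cores receive a random perturbation of size $\sigma$. Our algorithm reaches total variation error $\eps$ in time bounded by a fixed polynomial in $d,n,r,1/\sigma$ and $1/\eps$. It is given no sketch functions, and no singular value is assumed to be large. The same guarantee holds for perturbed hidden Markov models with time-dependent parameters and any number of states, even over a binary alphabet. It also holds for probabilistic automata in which only the start and stop weights are perturbed. Without the perturbation, each of these problems is as hard as learning parity with noise. The perturbed models may still be very ill-conditioned. We prove instead that their hidden forward and backward messages can be read from the tangent spaces of observable marginals, and we use this to build sketches that square the error in every round.
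\end{abstract}

\maketitle

\section{Introduction}
A generative model for a distribution $p$ on $[n]^d$ is a procedure, built from samples of $p$, that produces new samples with nearly the same law. This requires structure in $p$ when $d$ is large. One widely used structure is the tensor train (TT) format \cite{Ose},
\begin{equation}\label{eq:TT}
p(x_1,\dots,x_d)=G_1(x_1)G_2(x_2)\cdots G_d(x_d),
\end{equation}
where the \emph{core} $G_k(x)$ is an $r_{k-1}\times r_k$ matrix, $r_0=r_d=1$, and all $r_k\le r$. Markov chains, mixtures of product distributions, hidden Markov models (HMMs) and probabilistic automata all have this form.

Hur, Hoskins, Lindsey, Stoudenmire and Khoo \cite{HHLSK} showed that the cores can be computed from the sample averages of a few \emph{sketch functions}. The sketch functions must capture the row and column spaces of the unfolding matrices of $p$, and the sketched matrices must be well conditioned. They constructed sketches for Markov models, and they left HMMs and more general models open. The underlying question is whether low TT rank makes a distribution efficiently learnable.

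In the worst case the answer is almost certainly no. The distribution $2^{-d}(1+\frac12\prod_{k\in J}x_k)$ on $\{\pm1\}^d$ has TT rank two, and learning it for an unknown set $J$ is the problem of learning parity with noise. The same obstruction is classical for automata \cite{KMRRSS} and for HMMs \cite{MR}. We prove that every obstruction of this kind is fragile, in the sense of smoothed analysis \cite{ST}.

\begin{theorem}[Informal statement of Theorem \ref{thm:main}]\label{thm:informal}
Take any distribution on $[n]^d$ of TT rank at most $r$, and let $p$ result from a random perturbation of size $\sigma$ of its cores. From independent samples of $p$, in time $\poly(d,n,r,1/\sigma,1/\delta,1/\eps)$, one can construct a sampler and an evaluator for a distribution $q$ such that $\|q-p\|_1\le\eps$ with probability at least $1-\delta$.
\end{theorem}

The degree of the polynomial is an absolute constant. We call the algorithm Tensor Train via Tangent Sketching (TT-TS). Its guarantee has the following features.
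\begin{itemize}
\item The sketches are learned from the data. The cores may have negative entries, and no mixing, observability or conditioning is assumed. The number of samples grows as $\eps^{-2}$, up to logarithms.
\item It covers perturbed HMMs with time-dependent parameters for all $r$ and all $n\ge2$. If no hidden state is rare, it is enough to perturb the emissions.
\item It covers probabilistic automata, whose transitions are the same at every step. Here it is enough to perturb the $2r$ start and stop weights.
\end{itemize}

\subsection{Prior work}
Earlier polynomial-time algorithms for these models mostly assume that hidden states are easy to tell apart, or else use queries in addition to samples.
\begin{itemize}
\item \textbf{In relation to sketching and spectral algorithms}: The method of \cite{HHLSK} has been extended to tree and hierarchical formats \cite{THKY,PCSK}, again with prescribed sketches and conditioning assumptions. The algorithms of \cite{MR,HKZ} require emission matrices of full rank, so that $r\le n$. When $r>n$, generic HMMs can be recovered from exact moments \cite{HGKD}, and observability yields quasi-polynomial time \cite{GMR}. Deterministic probabilistic automata can be learned when their states are distinguishable \cite{CT}.
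\item \textbf{In relation to smoothed and average-case analyses}: The closest result is due to Bhaskara, Chen, Perreault and Vijayaraghavan \cite{BCPV}. They learn HMMs with perturbed emissions when the transition matrix is sparse and well conditioned and the observations have dimension $n\ge r^{c}$, with an exponent that grows with $1/c$. Sharan, Kakade, Liang and Valiant \cite{SKLV} treat random emissions with sparse, well-conditioned transitions that put little mass on short cycles. They also show that for dense transitions and small alphabets the parameters cannot be recovered from polynomially many samples. Both positive results use the randomness to bound a condition number, a route that is closed in our setting (Remark \ref{rem:ill}). We remove the restrictions on the alphabet and on the transitions. On the other hand, these two papers recover the parameters and let all time steps share one random emission matrix, whereas we learn the distribution and, for HMMs, perturb each time step separately. Recently Cheng \cite{Cheng} learned uniformly random deterministic automata from labeled words, which is an average-case classification problem.
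\item \textbf{In relation to query algorithms}: Following \cite{KKMZ}, Liu and Moitra \cite{LM} learn every low-rank distribution when the learner may sample the continuation of any prefix it chooses. We use independent samples only. The idea of solving convex problems at sampling time to stop errors from compounding comes from \cite{LM} and, for a program over the whole prefix, from Golowich, Liu and Shetty \cite{GLS}. Our subroutine \textsc{Compressing} is a version of it.
\end{itemize}
Several other ingredients have known sources. The operator \eqref{eq:R} has the form of the projector onto the tangent space of the TT manifold \cite{LOV}, and our use of its product-form error is modeled on doubly robust estimation, see for example \cite{KU}. Lemma \ref{lem:project} uses a standard determinant potential. Lemma \ref{lem:bond} combines Cauchy sketches \cite{SWZ} with the exchangeability argument of \cite{CGKLPW}. Proposition \ref{prop:pencil} is a quantitative form of an observation of Flanders \cite{Fla} on spaces of matrices of bounded rank.

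\subsection{Organization}
Section \ref{sec:idea} explains the mechanism, and Section \ref{sec:alg} defines TT-TS. Section \ref{sec:cond} proves that TT-TS succeeds under a deterministic condition. Section \ref{sec:smooth} verifies this condition for the perturbed models, and Section \ref{sec:concl} lists what remains open. The appendices contain the deferred proofs.

\subsection{Notations}
Throughout, $n,d\ge2$ and $\eps,\delta\in(0,1)$. An \emph{interval} is a set $I=i:k=\{i,\dots,k\}\subseteq[d]$. The marginal of $p$ on $I$ is written $p_I$ and is regarded as a function on $[n]^{|I|}$. The $j$-th \emph{unfolding} of a function $f$ on $[n]^t$ is the matrix $f(x_{1:j};x_{j+1:t})$. If \eqref{eq:TT} holds, every unfolding of every $p_I$ has rank at most $r$. A \emph{slice} of $f$ is a function on $[n]^{t-1}$ obtained by fixing the first or the last variable.

For functions we use the norm $\|f\|_1=\sum_x|f(x)|$, and for operators the induced norm $\|\cdot\|$. An operator on functions of some of the variables also acts, with the same norm, on functions of all of them. Operators on disjoint sets of variables commute. We write $\bar P=\Id-P$. The Euclidean norm is $|\cdot|$, the standard basis vectors are $\be_s$, and $\one$ is the all-ones vector.

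For $v\in\bR^n$ with positive part $v_+$, let $\cN(v)=v_+/\|v_+\|_1$, or the uniform distribution if $v_+=0$. For nonzero $u\ge0$ the triangle inequality gives
\begin{equation}\label{eq:normalize}
\|\cN(v)-\cN(u)\|_1\le2\|v-u\|_1/\|u\|_1.
\end{equation}
We use Auerbach's lemma: every finite-dimensional normed space has a basis of unit vectors whose coordinate functionals have norm one. For a subspace of $\ell_1(\Omega)$, the Hahn--Banach theorem represents these functionals by functions $\Omega\to[-1,1]$.

Running times count exact real operations. These include comparisons, square roots, and draws of uniform and Cauchy random variables.

\section{Main idea of the algorithm}\label{sec:idea}
We start from an identity. Fix a length $t$. For $1\le j<t$, let $P_j$ be any operator on functions of $x_{1:j}$ and let $Q_j$ be any operator on functions of $x_{j+1:t}$. Put $P_0=Q_t=\Id$ and
\begin{equation}\label{eq:R}
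\cR=\sum_{j=1}^{t}P_{j-1}Q_j-\sum_{j=1}^{t-1}P_jQ_j .
\end{equation}
When the $P_j$ and $Q_j$ have small rank, $\cR f$ depends on few linear measurements of $f$. These measurements have the same shape as the sketched moments of \cite{HHLSK}.

\begin{prop}\label{prop:identity}
For every choice of the operators,
\begin{equation}\label{eq:identity}
\Id-\cR=\sum_{j=1}^{t-1}\bar P_j\bar Q_j-\sum_{j=2}^{t-1}\bar P_{j-1}\bar Q_j .
\end{equation}
\end{prop}

The proof is in Appendix \ref{app:identity}. Thus $\cR$ loses only what is missed on both sides of a cut. We use this fact twice.

First, a cut splits a tensor train as $p=\sum_s\alpha_s\otimes\beta_s$. In an HMM, the factors are the forward and backward messages of the hidden state $s$. Suppose that $P_j$ reproduces the $\alpha_s$ and $Q_j$ reproduces the $\beta_s$, each up to error $\eta$. Then \eqref{eq:identity} shows that $\cR p$ has error of order $\eta^2$. No matrix is inverted, so singular values play no role.

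Second, we must find such operators. A good approximation of $p$ does not reveal the messages through its rows and columns, because a large message may contribute very little to $p$. However, the derivative of a marginal $p_I$ with respect to its last core is a forward message times a function of one variable. The derivative with respect to its first core gives a backward message in the same way. We prove that at randomly perturbed parameters, each such derivative $D$ satisfies
\[
D=(X_j+Y_j)\,p_I
\]
at every cut $j$. Here $X_j$ acts on the left of the cut, $Y_j$ acts on the right, and both have polynomially bounded norm. Consequently, if $P_j$ and $Q_j$ nearly fix $p_I$, then $\bar P_j\bar Q_jD$ is small. By \eqref{eq:identity}, $D$ is then close to the range of $\cR$, which is a known space of small dimension.

Together, the two steps turn $\eta$-accurate models of the marginals of length $\ell$ into roughly $\eta^2$-accurate models of the marginals of length $\ell+1$. For inverse-polynomial $\eta$, the squaring outweighs all polynomial losses, and errors do not accumulate along the chain.

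One difficulty remains. Each new model calls the previous ones many times, so $d$ rounds would take exponential time. We therefore replace the models regularly by short descriptions. This raises the error from $\eta$ to about $\eta^{1/4}$, which three squarings more than repay.

\section{Description of the main algorithm: TT-TS}\label{sec:alg}
The algorithm takes a parameter $\Lambda\ge1$, whose meaning is given in Condition \ref{cond:tangent}. Each subroutine is run at some accuracy $\eta\in(0,\frac12]$. Within a subroutine, $C$ denotes a quantity bounded by
\begin{equation}\label{eq:C}
\big(dnr\Lambda\,\delta^{-1}\log_2(2/\eta)\big)^{c}
\end{equation}
for an absolute constant $c$, and it may change from line to line. An event holds \emph{with high probability} (w.h.p.) if, for any fixed $c'$, its failure probability can be brought below $\delta/(d\log_2(2/\eta))^{c'}$ by enlarging $c$.

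\begin{defn}
A function $f$ on a finite set $\Omega$ is \emph{explicit of height $H$} if we can evaluate $f$, and can evaluate and sample a distribution $\mu$ with $|f|\le H\mu$. A \emph{sketch of size $M$} is an operator
\[
Pf=\sum_i u_i\,\langle g_i,f\rangle
\]
with at most $M$ terms, where the \emph{sketch functions} $g_i\colon\Omega\to[-1,1]$ can be evaluated and the \emph{basis functions} $u_i$ are explicit with $\|u_i\|_1\le M$. A \emph{table of order $\ell$} is a family $(q_I)_{|I|\le\ell}$ of distributions that we can evaluate and sample. It is \emph{$\eta$-accurate} if $\|q_I-p_I\|_1\le\eta$ for all $|I|\le\ell$. The \emph{cost} of any of these objects is the largest running time of its routines.
\end{defn}

Linear combinations, tensor products and slices of explicit functions are explicit: take mixtures, products and one-variable sums of the distributions $\mu$. A sketch of size $M$ has norm at most $M^2$. The identity $\Id_n$ on $\bR^n$ is a sketch of size $n$, and a tensor product of sketches is a sketch. So if the $P_j$ and $Q_j$ are sketches, then $\cR$ is a signed sum of $2t-1$ sketches.

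The subroutine \textsc{Refining} raises the order of a table by one (up to $d$) and takes its accuracy from $\eta$ to $C\eta^2$. The subroutine \textsc{Compressing} lowers the cost to $C$ and takes the accuracy from $\eta$ to $C\eta^{1/4}$. Let $C_*(\eta)$ be the quantity \eqref{eq:C}, with $c$ large enough to serve for both. Fix $\eta_0=(dnr\Lambda/\delta)^{-c_0}$, with the absolute constant $c_0$ so large that
\begin{equation}\label{eq:eta0}
C_*(\eta)\le\eta^{-1/20}\qquad\text{for all }\eta\le\eta_0 .
\end{equation}
Let $\eta_*$ be the largest number of the form $2^{-i}\eta_0$, $i\ge0$, with $C_*(\eta_*)\eta_*^2\le\eps$.

\begin{algorithm}[ht]
\caption{TT-TS.}\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE Independent samples of $p$, and $n,d,r,\Lambda,\eps,\delta$.
\STATE Form an $\eta_0$-accurate table of order $1$ from empirical frequencies.
\FOR{$\ell=1$ to $d-1$}
\STATE Apply \textsc{Refining} three times, at accuracies $\eta_0$, $\eta_0^{7/4}$ and $\eta_0^{49/16}$.
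\STATE Keep the intervals of length at most $\ell+1$, and apply \textsc{Compressing} at accuracy $\eta_0^5$.
\ENDFOR
\STATE Set $\eta\leftarrow\eta_0$.
\WHILE{$\eta>\eta_*$}
\STATE Apply \textsc{Refining} at accuracy $\eta$, and set $\eta\leftarrow\max(\eta^{7/4},\eta_*)$.
\ENDWHILE
\STATE Apply \textsc{Refining} at accuracy $\eta_*$.
\RETURN $q_{1:d}$.
\end{algorithmic}
\end{algorithm}

\subsection{Details of the subroutines}
Both subroutines rest on two constructions of sketches, which are given in Appendix \ref{app:sketch}. Neither construction uses samples of $p$.

\begin{lemma}\label{lem:project}
Given $m\le C$ explicit functions $f_1,\dots,f_m$ of height $(C/\eta)^{O(1)}$, one can compute a sketch $P$ of size at most $C$ such that, w.h.p., $\|\bar Pf_b\|_1\le\eta$ for all $b$.
\end{lemma}

\begin{lemma}\label{lem:bond}
Given an $\eta$-accurate table of order $\ell$, an interval $I$ and $1\le j<|I|\le\ell$, one can compute a sketch $P_j$ on the first $j$ variables of $I$ and a sketch $Q_j$ on the remaining ones, both of size at most $C$, such that w.h.p.
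\begin{equation}\label{eq:bond}
\|\bar P_jp_I\|_1\le C\eta,\qquad\|\bar Q_jp_I\|_1\le C\eta .
\end{equation}
\end{lemma}

In both lemmas the basis functions have height $(C/\eta)^{O(1)}$. The running time and the cost of the output are at most $(C/\eta)^{O(1)}$ times the cost of the input.

\textsc{Refining} carries out the two steps of Section \ref{sec:idea}.

\begin{algorithm}[ht]
\caption{\textsc{Refining}.}\label{alg:refine}
\begin{algorithmic}[1]
\REQUIRE A table of order $\ell$, an accuracy $\eta$, and the empirical law $\hat p$ of $C\eta^{-4}$ fresh samples.
\STATE For each $I$ with $2\le|I|\le\ell$, compute all sketches $P_j,Q_j$ of Lemma \ref{lem:bond}. Let $\mathcal F_I$ be the set of basis functions of the terms of \eqref{eq:R}.
\STATE For $1\le a<\ell$, apply Lemma \ref{lem:project} to all slices of all functions in $\bigcup_{|I|=a+1}\mathcal F_I$. Call the resulting sketch $\Pi_a$, and put $\Pi_0=1$.
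\STATE For each $I$ of length $t\le\ell+1$, set $f_I=\cR\hat p_I$, where $\cR$ is now formed from
\[
P_j=\Pi_{j-1}\otimes\Id_n,\qquad Q_j=\Id_n\otimes\Pi_{t-j-1}\qquad(1\le j<t).
\]
\RETURN the table $q_{i:l}(x)=\prod_{k=i}^{l}\cN\big(f_{i:k}(x_{i:k-1},\cdot)\big)(x_k)$, for $l-i\le\ell$.
\end{algorithmic}
\end{algorithm}

\textsc{Compressing} treats each interval $I$ of the table separately. Relabel $I$ as $1:t$ and compute the sketches of Lemma \ref{lem:bond}. Collect the sketch functions of $P_j$ and $Q_j$ in column vectors $S_j(x_{1:j})$ and $T_j(x_{j+1:t})$, and put $S_0=1$. Let $\widehat{\mathbb E}$ be the average over $C\eta^{-2}$ fresh samples. For $a\in[n]$, store
\begin{equation}\label{eq:moments}
A_j=\widehat{\mathbb E}\big[S_jT_j^\top\big],\quad
B_j(a)=\widehat{\mathbb E}\big[S_{j-1}1_{\{x_j=a\}}T_j^\top\big]\quad(j<t),\qquad
b_j(a)=\widehat{\mathbb E}\big[S_{j-1}1_{\{x_j=a\}}\big]\quad(j\le t),
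\end{equation}
and discard everything else. The new distribution $q=q_I$ is defined one variable at a time. Suppose that $0\le k<t$ and that $q(x_{1:k})>0$ has been computed. For row vectors $c_1,\dots,c_k$, with $c_0=1$, put
\[
\rho_j(c)^2=|c_{j-1}B_j(x_j)-c_jA_j|^2+\eta^2|c_{j-1}|^2+\eta^2|c_j|^2 .
\]
Solve a strictly convex least-squares problem and set
\begin{equation}\label{eq:decode}
\hat c=\operatorname*{arg\,min}_c\sum_{j=1}^k\frac{\rho_j(c)^2}{q(x_{1:j})^2},\qquad
q(\,\cdot\mid x_{1:k})=\cN\big(\hat c_k\,b_{k+1}(\cdot)\big).
\end{equation}
The relations $c_{j-1}B_j(x_j)=c_jA_j$ correspond to the core determining equations of \cite{HHLSK}. Here they are solved approximately, and anew along each string.

\subsection{Complexity}\label{sec:complexity}
By \eqref{eq:eta0}, one call of \textsc{Refining} at accuracy $\eta\le\eta_0$ multiplies the cost of the table by $\eta^{-O(1)}$. Either subroutine runs in time $\eta^{-O(1)}$ times the cost of its input. The output of \textsc{Compressing} has cost at most $C$ whatever the input, since it uses only the matrices \eqref{eq:moments}. Hence each pass through the first loop takes time $\eta_0^{-O(1)}$. In the second loop $\log(1/\eta)$ grows geometrically, so the cost factors multiply to $\eta_*^{-O(1)}$.

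If $\eta_*<\eta_0$, then $\eps<C_*(2\eta_*)(2\eta_*)^2\le(2\eta_*)^{7/4}$. This gives $\eta_*\ge\eps/2$ and $\eta_*^{-4}\le16\,C_*(2\eta_*)^2\eps^{-2}$. The total running time is therefore $\poly(d,n,r,\Lambda,1/\delta,1/\eps)$, and the number of samples is
\begin{equation}\label{eq:samples}
\poly\big(d,n,r,\Lambda,1/\delta,\log(2/\eps)\big)\,\eps^{-2}.
\end{equation}

\section{Conditions for recovery for TT-TS}\label{sec:cond}
This section isolates the one property of $p$ that TT-TS needs besides low rank.

\begin{defn}
Let $t=|I|\ge2$. A function $D$ on $[n]^t$ is a \emph{unit tangent at $p_I$} if for each $1\le j<t$ there are operators $X_j$ on functions of $x_{1:j}$ and $Y_j$ on functions of $x_{j+1:t}$ with
\[
D=(X_j+Y_j)\,p_I,\qquad\|X_j\|+\|Y_j\|\le1 .
\]
For $a\ge1$, let $\cM_a$ be the set of all slices of unit tangents at marginals of length $a+1$.
\end{defn}

A unit tangent satisfies $\|D\|_1\le1$, and $p_I$ is a unit tangent at itself.

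\begin{condition}\label{cond:tangent}
For every interval $I$, all $a,b\ge1$ with $a+b+2\le|I|$, and every $w\in[n]^{|I|-a-b}$, the function $p_I(\cdot,w,\cdot)$ on $[n]^a\times[n]^b$ is a finite sum
\[
p_I(\cdot,w,\cdot)=\sum_i\lambda_i\,\alpha_i\otimes\beta_i,\qquad\alpha_i\in\cM_a,\quad\beta_i\in\cM_b,\quad\sum_i|\lambda_i|\le\Lambda .
\]
\end{condition}

\begin{theorem}\label{thm:recovery}
Let $p$ have TT rank at most $r$ and satisfy Condition \ref{cond:tangent}. With probability at least $1-\delta$, the output $q$ of Algorithm \ref{alg:main} satisfies $\|q-p\|_1\le\eps$. The running time and the cost of $q$ are $\poly(d,n,r,\Lambda,1/\delta,1/\eps)$, and the number of samples is \eqref{eq:samples}.
\end{theorem}

The proof needs one lemma for each subroutine.

\begin{lemma}\label{lem:refine}
Under the assumptions of Theorem \ref{thm:recovery}, if the input of \textsc{Refining} is $\eta$-accurate, then w.h.p.\ its output is $C\eta^2$-accurate.
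\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:messages}
\|\bar\Pi_a\alpha\|_1\le C\eta\qquad\text{for all }\alpha\in\cM_a,\ 1\le a<\ell .
\end{equation}
Let $\alpha$ be a slice of a unit tangent $D$ at $p_I$, where $|I|=a+1$. Let $P_j$, $Q_j$ and $\cR$ be the operators from line 1 for this interval. For $i\in\{j-1,j\}$, the operators $\bar P_i$ and $X_j$ act on $x_{1:j}$, so they commute with $\bar Q_j$ and $Y_j$. Therefore
\[
\bar P_i\bar Q_jD=\bar P_iX_j(\bar Q_jp_I)+\bar Q_jY_j(\bar P_ip_I).
\]
This has norm at most $C\eta$ by \eqref{eq:bond}, and \eqref{eq:identity} gives $\|D-\cR D\|_1\le C\eta$. Since $\|D\|_1\le1$, the function $\cR D$ is a combination of the at most $C$ elements of $\mathcal F_I$ with coefficients in $[-1,1]$. Taking slices, $\alpha$ is within $C\eta$ of such a combination of the functions used in line 2. Lemma \ref{lem:project} and the bound $\|\bar\Pi_a\|\le C$ now give \eqref{eq:messages}.

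Next let $|I|=t\le\ell+1$, and let $\cR$ be the operator from line 3. Since $\bar\Pi_0=0$, every nonzero term of \eqref{eq:identity} has the form $\bar\Pi_a\otimes\Id\otimes\bar\Pi_b$, where $a,b\ge1$ and $\Id$ acts on two or three variables. By Condition \ref{cond:tangent} and \eqref{eq:messages},
\[
\|(\bar\Pi_a\otimes\Id\otimes\bar\Pi_b)p_I\|_1=\sum_w\|(\bar\Pi_a\otimes\bar\Pi_b)\,p_I(\cdot,w,\cdot)\|_1\le n^3\Lambda\,(C\eta)^2 .
\]
Hence $\|p_I-\cR p_I\|_1\le C\eta^2$. The operator $\cR$ involves at most $C$ sketch functions. They take values in $[-1,1]$ and are independent of $\hat p$. By Hoeffding's inequality, w.h.p.\ their means under $\hat p_I$ and $p_I$ differ by at most $\eta^2$. It follows that $\|f_I-p_I\|_1\le C\eta^2$.

Finally, replace the conditional laws of $p_{i:l}$ by those of $q_{i:l}$ one at a time, and use \eqref{eq:normalize}:
\[
\|q_{i:l}-p_{i:l}\|_1\le\sum_{k=i}^l\ \sum_{y\in[n]^{k-i}}p_{i:k-1}(y)\,\big\|\cN(f_{i:k}(y,\cdot))-\cN(p_{i:k}(y,\cdot))\big\|_1\le2\sum_{k=i}^l\|f_{i:k}-p_{i:k}\|_1\le C\eta^2 .\qedhere
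\]
\end{proof}

\begin{lemma}\label{lem:compress}
Let $p$ have TT rank at most $r$. If the input of \textsc{Compressing} is $\eta$-accurate, then w.h.p.\ its output is $C\eta^{1/4}$-accurate.
\end{lemma}

\begin{proof}
Fix an interval, relabel it as $1:t$, and write $p$ for its marginal. Let $A_j^\star,B_j^\star,b_j^\star$ be the population versions of \eqref{eq:moments}. W.h.p., \eqref{eq:bond} holds and every entry in \eqref{eq:moments} is within $\eta$ of its population value. Collect the basis functions of $P_j$ in a row vector $U_j(x_{1:j})$, with $U_0=1$, and those of $Q_j$ in a column vector $V_j(x_{j+1:t})$.

\emph{Small residuals imply a small error.} For $z\in[n]^{t-j}$ put $\Psi_j(z)=\sum_yS_j(y)p(y,z)$, so that $\Psi_0=p$. For $1\le j<t$ define
\[
E_j(z)=\Psi_j(z)-A_jV_j(z),\qquad E_j'(a,z)=\Psi_{j-1}(a,z)-B_j(a)V_j(z).
\]
With $A_j^\star$ and $B_j^\star$ in place of $A_j$ and $B_j$, these would be the contractions of $\bar Q_jp$ with $S_j$ and $S_{j-1}$. So $\sum_z|E_j(z)|$ and $\sum_{a,z}|E'_j(a,z)|$ are at most $C\eta$, and the measure
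\[
\nu_j(z)=|V_j(z)|+\eta^{-1}|E_j(z)|+\eta^{-1}\sum_a|E'_j(a,z)|
\]
has total mass at most $C$. For every $c$,
\[
c_{j-1}\Psi_{j-1}(x_j,z)-c_j\Psi_j(z)=\big(c_{j-1}B_j(x_j)-c_jA_j\big)V_j(z)+c_{j-1}E_j'(x_j,z)-c_jE_j(z),
\]
and the right side is at most $\rho_j(c)\nu_j(z)$ in absolute value. Put $z=x_{j+1:t}$ and add over $j=1,\dots,k$. The left sides telescope to $p(x)-c_k\Psi_k(x_{k+1:t})$. Summing over $x_{k+1:t}$, we obtain for $1\le k<t$
\begin{equation}\label{eq:certificate}
\sum_a\big|p(x_{1:k},a)-c_kb_{k+1}(a)\big|\le\sum_{j=1}^k\rho_j(c)\,\nu_j(x_{j+1:k})+C\rho_k(c).
\end{equation}
Here $\nu_j(x_{j+1:k})$ is a marginal of $\nu_j$, and it is the total mass when $j=k$. The last term accounts for $b_{k+1}-b^\star_{k+1}$, because $\eta|c_k|\le\rho_k(c)$. For $k=0$ the left side is at most $n\eta$.

\emph{Small residuals are attainable.} Take $c_j^\star=U_j(x_{1:j})$. Then
\[
c^\star_{j-1}B_j^\star(x_j)-c_j^\star A_j^\star=\sum_z\big(P_{j-1}p-P_jp\big)(x_{1:j},z)\,T_j(z)^\top .
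\]
By \eqref{eq:bond}, $\|P_{j-1}p-P_jp\|_1\le C\eta$. Also $\sum_y|U_j(y)|\le C$. So $\rho_j^\star:=\rho_j(c^\star)$ depends only on $x_{1:j}$, and $\sum_{x_{1:j}}\rho_j^\star\le C\eta$.

\emph{Typical strings.} Let $\tau=\eta^{1/4}$. Call a string $x$ with $p(x)>0$ \emph{good} if
\[
\rho_j^\star\le\frac\eta\tau\,p(x_{1:j})\quad\text{and}\quad p(x_{1:j})\,\nu_j(x_{j+1:k})\le\frac{p(x_{1:k})}{\tau}\qquad(1\le j\le k<t),
\]
and $p(x_{k+1}\mid x_{1:k})\ge\tau$ for $0\le k<t$. Under $p$, the ratio $\rho_j^\star/p(x_{1:j})$ has mean at most $C\eta$, and $p(x_{1:j})\nu_j(x_{j+1:k})/p(x_{1:k})$ has mean at most $C$. Each requirement of the last kind fails with probability at most $n\tau$. By Markov's inequality, good strings have probability at least $1-C\tau$.

Fix a good $x$, and suppose that $q(x_{1:j})/p(x_{1:j})\in[\frac12,2]$ for all $j\le k$. The objective in \eqref{eq:decode} is at most $4t\eta^2/\tau^2$ at $c^\star$. Hence $\rho_j(\hat c)\le4\sqrt t\,(\eta/\tau)\,p(x_{1:j})$ for $j\le k$. The right side of \eqref{eq:certificate} at $\hat c$ is then at most $C(\eta/\tau^2)p(x_{1:k})=C\tau^2p(x_{1:k})$. By \eqref{eq:normalize} and $p(x_{k+1}\mid x_{1:k})\ge\tau$,
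\[
\left|\frac{q(x_{k+1}\mid x_{1:k})}{p(x_{k+1}\mid x_{1:k})}-1\right|\le C_1\tau ,
\]
where $C_1$ is of the form \eqref{eq:C} and does not depend on $k$. We may assume $C_1t\tau\le\frac12$, since otherwise the lemma is trivial. Then $(1\pm C_1\tau)^t\in[\frac12,2]$, so the induction on $k$ continues to the end and gives $q(x)\ge(1-C_1t\tau)p(x)$. Therefore $\|q-p\|_1=2\sum_x(p(x)-q(x))_+\le C\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recovery}]
Suppose that all calls succeed. By Lemma \ref{lem:refine} and \eqref{eq:eta0}, \textsc{Refining} turns accuracy $\eta\le\eta_0$ into accuracy $\eta^{7/4}$. If a pass through the first loop starts with an $\eta_0$-accurate table of order $\ell$, then three such calls give accuracy $\eta_0^{343/64}\le\eta_0^5$. By Lemma \ref{lem:compress}, the pass ends with a table of order $\ell+1$ and accuracy $C_*(\eta_0^5)\eta_0^{5/4}\le\eta_0$. So the first loop ends with an $\eta_0$-accurate table of order $d$. The second loop makes it $\eta_*$-accurate, and the last call gives accuracy $C_*(\eta_*)\eta_*^2\le\eps$.

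There are at most $4d$ calls before the second loop, and within that loop $\log(1/\eta)$ grows geometrically. So the failure probabilities add up to less than $\delta$ for a suitable absolute constant $c'$. The resource bounds were proved in Section \ref{sec:complexity}.
\end{proof}

\section{Application of TT-TS to smoothed models}\label{sec:smooth}
We now define the perturbed models and show that they satisfy Condition \ref{cond:tangent} with a polynomially bounded $\Lambda$.

\subsection{Choice of perturbation}
A perturbation of signed cores must keep $p$ nonnegative, so we first fix their scaling. We say that the cores in \eqref{eq:TT} are \emph{normalized} if $\sum_xG_k(x)\one=\one$ for all $k$, and every row $v$ of every product $G_j(x_j)\cdots G_k(x_k)$ satisfies
\begin{equation}\label{eq:cone}
\max_s|v_s|\le v\one .
\end{equation}
For nonnegative cores, \eqref{eq:cone} is automatic. Normalized cores define a probability distribution, and the entries of all their products lie in $[-1,1]$.

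Let $\sigma\in(0,1]$. In (T) and (H) below, each $\xi$ is an independent uniformly random point of the probability simplex of the appropriate dimension.

\begin{itemize}
\item[(T)] \textbf{Tensor trains.} Start from any normalized cores. For each $k$ and each $s\in[r_{k-1}]$, replace the vector $g=(G_k(x)_{ss'})_{x,s'}$ by
\[
(1-\sigma)g+\sigma\big((1-\kappa)\mathbf u+\kappa\xi\big),
\]
where $\mathbf u$ is the uniform probability vector and $\kappa=1/(2nr^2)$. For nonnegative cores, $\kappa=1$ is also allowed.
\item[(H)] \textbf{Hidden Markov models.} Start from any HMM with states $s_1,\dots,s_d\in[r]$, initial law $\pi$, transitions $s_k\sim\Gamma_k(s_{k-1},\cdot)$ and emissions $x_k\sim O_k(s_k,\cdot)$. Replace each of these probability vectors $g$ by $(1-\sigma)g+\sigma\xi$.
\item[(A)] \textbf{Probabilistic automata.} Start from any automaton with $r$ states and $n-2$ letters. It has a start distribution $\pi^\circ$ (a row vector), a nonnegative matrix $K(x)$ for each letter, and stop probabilities $f^\circ$. With $K_+=\sum_xK(x)$, we have $K_+\one+f^\circ=\one$. Assume $\sum_{m\ge0}K_+^m\one\le L\one$, which says that the expected run from any state has length at most $L$. Add independent uniform variables on $[0,\sigma]$ to the entries of $\pi^\circ$ and $f^\circ$, obtaining $\pi$ and $f$. A word $\omega$ receives probability $\pi K(\omega)f/Z$, where $K(\omega)=K(\omega_1)K(\omega_2)\cdots$ and $Z$ is the normalizing constant. Let $p$ be the law of the first $d$ symbols of $\omega\$\#\#\cdots$, where $\$$ and $\#$ are the two remaining symbols.
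\end{itemize}

Model (T) covers the whole class of low-rank distributions. The choice of basis in the next proof is the barycentric spanner used in \cite{LM}.

\begin{lemma}\label{lem:normal}
Every distribution of TT rank at most $r$ has normalized cores with all $r_k\le r$. The perturbation in (T) maps normalized cores to normalized cores.
\end{lemma}

\begin{proof}
For each $k$, the conditional laws $p(\cdot\mid y)$ of $x_{k+1:d}$, over prefixes $y\in[n]^k$ of positive probability, span a space of dimension $r_k\le r$. Among them choose a basis of maximal volume. By Cramer's rule, the coordinate vector $v(y)$ of $p(\cdot\mid y)$ has entries in $[-1,1]$. Comparing total masses gives $v(y)\one=1$. Let $G_k(x)$ be the matrix, in these bases, of the linear map that fixes the variable $x_k$ to $x$. Then $v(y)G_k(x)=p(x\mid y)\,v(y,x)$, with the right side read as zero if $p(x\mid y)=0$. Every standard basis vector equals some $v(y)$, so \eqref{eq:TT} and both requirements follow.

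Let $\mathcal C_k$ be the convex cone generated by the standard basis vectors and by the rows of all products that end with $G_k$. All its elements satisfy \eqref{eq:cone}, and $\mathcal C_{k-1}G_k(x)\subseteq\mathcal C_k$. Write the perturbed core as $(1-\sigma)G_k(x)+\sigma\Xi_k(x)$. For $v\in\mathcal C_{k-1}$, every entry of $v\,\Xi_k(x)$ is at least $(\frac{1-\kappa}{nr}-\kappa r)\,v\one\ge0$. So the perturbed cores also map $\mathcal C_{k-1}$ into $\mathcal C_k$, and the row sums are unchanged. The case of nonnegative cores with $\kappa=1$ is immediate.
\end{proof}

\subsection{Recovery for smoothed models}
\begin{theorem}\label{thm:main}
Let $p$ be produced by (T), (H) or (A) from an arbitrary starting model, and put $L=1$ in the first two cases. There is a value $\Lambda=\poly(d,n,r,L,1/\sigma,1/\delta)$ for which the following holds. With probability at least $1-\delta$ over the perturbation, the samples and the algorithm's own randomness, TT-TS (run with $\delta/2$ in place of $\delta$) returns a distribution $q$ with $\|q-p\|_1\le\eps$. It uses
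\[
\poly\big(d,n,r,L,1/\sigma,1/\delta,\log(2/\eps)\big)\,\eps^{-2}
\]
samples. Its running time, and the time to evaluate or sample $q$, are $\poly(d,n,r,L,1/\sigma,1/\delta,1/\eps)$.

In (H), if $\Pr(s_k=s)\ge\pi_{\min}$ for all $k$ and $s$, it suffices to perturb the emissions. The polynomials then also depend on $1/\pi_{\min}$.
\end{theorem}

The main tool is the following fact about a line of low-rank matrices, proved in Appendix \ref{app:pencil}. Its bound does not depend on the dimensions, norms or singular values of the matrices.

\begin{prop}\label{prop:pencil}
Let $M$ and $D$ be real matrices of the same shape, each of rank at most $r$. Let $\theta$ be a real random variable with density at most $1/\varsigma$, and put $M_\theta=M+\theta D$. With probability at least $1-\delta'$ there are matrices $X,Y$ whose $\ell_1\to\ell_1$ norms satisfy
\[
\|X\|+\|Y\|\le\frac{2^{12}r^7}{\varsigma\delta'}\qquad\text{and such that}\qquad D=XM_\theta+M_\theta Y^\top .
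\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:recovery}, it suffices to verify Condition \ref{cond:tangent} with probability at least $1-\delta/2$. In each case we consider $I=i:l$ and $a,b,w$ as in that condition, so that $w$ occupies the positions from $i+a$ to $l-b$.

We use two facts about a uniform point $\xi$ of the simplex in $\bR^m$, $m\ge2$. Each coordinate is below $t$ with probability at most $mt$. Given all coordinates except two, each of these two is uniform between zero and their sum.

\emph{Model (T).} Fix $k,s,s'$. Condition on all the randomness except the two coordinates of $\xi$ that enter $G_k(1)_{ss'}$ and $G_k(2)_{ss'}$. What remains is a scalar $\theta$ that is added to the first entry and subtracted from the second. Except with probability $\delta'$, it is uniform on an interval of length at least $\sigma\kappa\delta'/(nr)$. For every interval $J\ni k$, the marginal $p_J$ is affine in $\theta$. Its value at $\theta=0$ and its derivative both have unfoldings of rank at most $r$. Apply Proposition \ref{prop:pencil} to each unfolding, and take a union bound over $k,s,s',J$ and the cut, with $\delta'=\delta/(8d^4r^2)$. With probability at least $1-\delta/4$, all these derivatives become unit tangents after division by some $\Lambda_0=\poly(d,n,r,1/\sigma,1/\delta)$.

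Let $\pi_k=\prod_{j\le k}\sum_xG_j(x)$, which is a row vector with sum one, and define
\[
\alpha_s(y)=\big(\pi_{i-1}G_i(y_1)\cdots G_{i+a-1}(y_a)\big)_s,\qquad
\beta_{s'}(z)=\big(G_{l-b+1}(z_1)\cdots G_l(z_b)\one\big)_{s'} .
\]
For $k=i+a$ and $J=i:k$, the derivative is $\alpha_s\otimes(\be_1-\be_2)$. Hence $\alpha_s/\Lambda_0\in\cM_a$. For $k=l-b$ and $J=k:l$, the derivative is $(\pi_{k-1})_s\,(\be_1-\be_2)\otimes\beta_{s'}$. Some $s$ has $(\pi_{k-1})_s\ge1/r$, and hence $\beta_{s'}/(r\Lambda_0)\in\cM_b$. Finally,
\[
p_I(\cdot,w,\cdot)=\sum_{s,s'}\big(G_{i+a}(w_1)\cdots G_{l-b}(w_{|w|})\big)_{ss'}\ \alpha_s\otimes\beta_{s'},
\]
and the coefficients lie in $[-1,1]$. So Condition \ref{cond:tangent} holds with $\Lambda=r^3\Lambda_0^2$.

\emph{Model (H).} Apply the same argument to the pair of entries $O_k(s,1)$ and $O_k(s,2)$. It uses only the perturbation of the emissions. Define
\[
\alpha_s(y)=\Pr(x_{i:i+a-1}=y,\ s_{i+a}=s),\qquad\beta_{s}(z)=\Pr(x_{l-b+1:l}=z\mid s_{l-b}=s).
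\]
The two derivatives are now $\alpha_s\otimes(\be_1-\be_2)$ and $\Pr(s_{l-b}=s)\,(\be_1-\be_2)\otimes\beta_s$. Moreover,
\[
p_I(\cdot,w,\cdot)=\sum_{s,s'}\Pr(x_{i+a:l-b}=w,\ s_{l-b}=s'\mid s_{i+a}=s)\ \alpha_s\otimes\beta_{s'} .
\]
So Condition \ref{cond:tangent} holds with $\Lambda=r^2\Lambda_0^2/\pi_{\min}$. If $\pi$ and the $\Gamma_k$ are perturbed as well, then with probability at least $1-\delta/4$ all their entries are at least $\sigma\delta/(4dr^3)$. This number then serves as $\pi_{\min}$.

\emph{Model (A).} We have $1\le Z\le(1+r)(1+L)$. With probability at least $1-\delta/4$ we also have $\pi f\ge(\sigma\delta/8)^2$. For vectors $u,v$, let $p^{u,v}$ be the image of the measure $\omega\mapsto uK(\omega)v$ under padding and truncation. It is bilinear in $(u,v)$, and $p=p^{\pi,f}/Z$. Every unfolding of every $p_J^{u,v}$ has rank at most $r+1$: the rows indexed by strings of letters span at most $r$ dimensions, and the other rows are supported on the column $\#\cdots\#$. We therefore use the rank bound $r+1$, and apply Proposition \ref{prop:pencil} with $\theta=\pi_s$ and with $\theta=f_s$. With probability at least $1-\delta/4$, all $p_J^{\be_s,f}$ and $p_J^{\pi,\be_s}$ become unit tangents at $p_J$ after division by some $\Lambda_0=\poly(d,r,L,1/\sigma,1/\delta)$. Define
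\[
\alpha_s=p^{\pi,\be_s}_{i:i+a}(\cdot,\$),\qquad\beta_s=p_{1:b}^{\be_s,f}=\sum_xp_{1:b+1}^{\be_s,f}(\cdot,x),\qquad\beta_\#=\frac{Z}{\pi f}\,p_{1:b+1}(\$,\cdot).
\]
Each of these is a combination of elements of $\cM_a$ or $\cM_b$ whose coefficients have a polynomially bounded sum. The value $\alpha_s(y)$ equals $(\pi K_+^{i-1}K(y))_s$ if $y$ consists of letters, and is zero otherwise. The function $\beta_\#$ is the indicator of $\#\cdots\#$. Unless $p_I(\cdot,w,\cdot)$ vanishes, one of three cases occurs.
\begin{itemize}
\item If $w$ consists of letters, then $p_I(\cdot,w,\cdot)=Z^{-1}\sum_{s,s'}K(w)_{ss'}\,\alpha_s\otimes\beta_{s'}$.
\item If $w=\omega\$\#\cdots\#$ for a nonempty word $\omega$, then $p_I(\cdot,w,\cdot)=Z^{-1}\sum_s(K(\omega)f)_s\,\alpha_s\otimes\beta_\#$.
\item If $w_1\in\{\$,\#\}$, then $p_I(\cdot,w,\cdot)=p_{i:i+a}(\cdot,w_1)\otimes\beta_\#$, and the first factor lies in $\cM_a$.
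\end{itemize}
All coefficients shown lie in $[0,2]$, so Condition \ref{cond:tangent} holds with a polynomially bounded $\Lambda$.
\end{proof}

\begin{remark}\label{rem:ill}
The perturbation does not make the models well conditioned. In (H), take outputs in $\{\pm1\}$ and start from uniform emissions. Given the hidden path, the outputs are independent with means in $[-\sigma,\sigma]$. So, given any one state, a product of $m$ distinct outputs has mean at most $\sigma^m$ in absolute value. A window of length $c\log r$ carries fewer than $r$ monomials of degree below $c'\log r$, for a small $c'>0$ depending on $c$. The matrix of window probabilities given the state thus has $r$-th singular value at most $\poly(r)\,\sigma^{c'\log r}$. For $\sigma=1/r$ this is smaller than every inverse polynomial.
\end{remark}

\section{Conclusion}\label{sec:concl}
Low TT rank suffices for generative modeling in polynomial time, once the model is perturbed by an inverse-polynomial amount. Suitable sketches need not be designed for each model, because the tangent spaces of shorter marginals supply them.

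The result has limits. The exponents are large, and we make no claim about practical performance. The dependence on $1/\delta$ is polynomial, so we do not bound the expected running time. The output is an autoregressive model, and we do not know whether a tensor train of rank $\poly(r)$ can be returned instead. Finally, Theorem \ref{thm:main} does not cover an HMM that never stops and in which all time steps share the same perturbation, since our proof varies the two ends of an interval while keeping its interior fixed. This case, and the extension to tree tensor networks, remain open.

\appendix

\section{Validity of the reconstruction identity}\label{app:identity}
\begin{proof}[Proof of Proposition \ref{prop:identity}]
Put $\Sigma=\sum_{j=1}^{t-1}(P_j+Q_j)$. Expanding the products and using $P_0=Q_t=\Id$,
\[
\sum_{j=1}^{t-1}\bar P_j\bar Q_j=(t-1)\Id-\Sigma+\sum_{j=1}^{t-1}P_jQ_j,\qquad
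\sum_{j=1}^{t}\bar P_{j-1}\bar Q_j=(t-2)\Id-\Sigma+\sum_{j=1}^{t}P_{j-1}Q_j .
\]
The difference of the right sides is $\Id-\cR$. The terms $j=1$ and $j=t$ on the left of the second equation vanish.
\end{proof}

\section{Construction of the sketches}\label{app:sketch}
\begin{proof}[Proof of Lemma \ref{lem:project}]
Averaging the given distributions, we obtain one distribution $\mu$ and a number $1\le H\le(C/\eta)^{O(1)}$ with $|f_b|\le H\mu$ for all $b$. For $\theta\in\bR^m$ write $f_\theta=\sum_b\theta_bf_b$. For $g\colon\Omega\to[-1,1]$, the vector $w(g)=(\langle g,f_b\rangle)_b$ is the mean under $\mu$ of $(gf_b/\mu)_b$. A sample average $\hat w(g)$ always satisfies $|\hat w(g)|\le H\sqrt m$.

Let $\kappa=\eta/(4\sqrt m)$. Start with the $m\times m$ matrix $W=\kappa^2\Id$ and repeat the following step. Compute a Cholesky factorization $W^{-1}=\sum_{a=1}^m\theta^a(\theta^a)^\top$. For each $a$, put $g=\operatorname{sign}f_{\theta^a}$ and compute $\hat w(g)$ from fresh draws of $\mu$. If some $a$ has $\hat w(g)\cdot\theta^a\ge1$, store one such $g$ and add $\hat w(g)\hat w(g)^\top$ to $W$. Otherwise stop.

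Each update multiplies $\det W$ by $1+\hat w^\top W^{-1}\hat w\ge2$. After $M$ updates, $2^M\kappa^{2m}\le\det W\le(\kappa^2+MH^2)^m$. Hence $M\le M_0=O(m\log(2mH/\kappa))\le C$. By Hoeffding's inequality, $(C/\eta)^{O(1)}$ draws ensure that w.h.p.\ every estimate satisfies $|\hat w(g)-w(g)|\le\kappa/M_0$.

At termination we have $|\theta^a|\le1/\kappa$, and so $\|f_{\theta^a}\|_1=w(\operatorname{sign}f_{\theta^a})\cdot\theta^a\le2$. For every $v\in\bR^m$, the Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:W}
\|f_{W^{-1}v}\|_1=\Big\|\sum_a(\theta^a\cdot v)f_{\theta^a}\Big\|_1\le2\sqrt m\,(v^\top W^{-1}v)^{1/2}.
\end{equation}
Let $g_1,\dots,g_M$ be the stored functions, with vectors $w_i$ and $\hat w_i$. Put $u_i=f_{W^{-1}\hat w_i}$ and $P=\sum_iu_i\langle g_i,\cdot\rangle$. Since $\hat w_i^\top W^{-1}\hat w_i\le1$, we have $\|u_i\|_1\le2\sqrt m$. We also have $|W^{-1}\hat w_i|\le1/\kappa$, which bounds the height. Finally, $\bar Pf_b=f_{W^{-1}v}$ for
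\[
v=W\be_b-\sum_i\hat w_i\,w_{i,b}=\kappa^2\be_b+\sum_i\hat w_i\,(\hat w_{i,b}-w_{i,b}).
\]
By \eqref{eq:W}, $\|\bar Pf_b\|_1\le2\sqrt m\,(\kappa+M\kappa/M_0)\le\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bond}]
By symmetry it is enough to construct $P=P_j$. Write $p(y,z)$ for the $j$-th unfolding of $p_I$, and $p'(z)$ for its column sums. Let $q(y,z)$, $\mu(y)$ and $\mu'(z)$ be the entries of the table for $I$ and for its two parts.

\emph{Truncation.} Expand each column of $p$ in an Auerbach basis $(u_b)$ of the column space. This gives $p(y,z)\le\nu(y)p'(z)$, where $\nu=\sum_b|u_b|$ has mass at most $r$. The set $\{\nu>(r/\eta)\mu\}$ has $\mu$-mass at most $\eta$, and hence $p$-mass at most $2\eta$. The set $\{p'>2\mu'\}$ also has $p$-mass at most $2\eta$. Outside these two sets, $p\le(2r/\eta)\,\mu\otimes\mu'$. Therefore
\[
F=\min\big(q,\ (2r/\eta)\,\mu\otimes\mu'\big)
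\]
satisfies $\|F-p\|_1\le5\eta$. Let $p^\circ$ be $p$ with the columns in $\{p'>2\mu'\}$ set to zero. It has rank at most $r$, and
\[
\|p-p^\circ\|_1\le2\eta,\qquad\|F-p^\circ\|_1\le7\eta,\qquad\|p^\circ(\cdot,z)\|_1\le2\mu'(z).
\]

\emph{Construction.} Let $\delta'$ be one twentieth of the permitted failure probability, and let $m=\lceil16/\eta^2\rceil$ and $k=\lceil r/\delta'\rceil$. Consider the random vector
\[
\gamma=\frac1m\sum_{i=1}^m\frac{\zeta_i}{\mu'(z_i)}\,\be_{z_i},
\]
where the $z_i\sim\mu'$ and the standard Cauchy variables $\zeta_i$ are all independent. Draw $k$ independent copies $\gamma_1,\dots,\gamma_k$. Declare failure if some Cauchy variable exceeds $mk/\delta'$ in absolute value, which has probability at most $\delta'$. Otherwise $|F\gamma_a|\le C\eta^{-3}\mu$, so the functions $F\gamma_a$ are explicit. Let $P$ be the sketch that Lemma \ref{lem:project} produces from them.

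\emph{Analysis.} We have $\mathbb E[|\zeta|1_{\{|\zeta|\le t\}}]\le\log(1+t)$. So on the event that no failure is declared, $\|(F-p^\circ)\gamma_a\|_1$ has integral at most $7\eta\log(1+mk/\delta')$. By Markov's inequality, all $k$ of these norms are at most $C\eta$, except with probability $\delta'$. Lemma \ref{lem:project} then gives
\begin{equation}\label{eq:fixed}
\|\bar Pp^\circ\gamma_a\|_1\le C\eta\qquad(1\le a\le k).
\end{equation}

Let $\gamma$ be a further independent copy. The $k+1$ vectors $p^\circ\gamma_1,\dots,p^\circ\gamma_k,p^\circ\gamma$ span at most $r$ dimensions. Choosing among them a basis of maximal volume shows that all but at most $r$ of them are combinations of the others with coefficients in $[-1,1]$. By exchangeability, $p^\circ\gamma$ is an exception with probability at most $r/(k+1)\le\delta'$. So, except with probability $8\delta'$ over $\gamma_1,\dots,\gamma_k$, it is an exception with conditional probability at most $1/8$. Fix $\gamma_1,\dots,\gamma_k$ and $P$ for which this and \eqref{eq:fixed} hold, and put $N=\bar Pp^\circ$. Then
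\begin{equation}\label{eq:upper}
\Pr\nolimits_\gamma\big(\|N\gamma\|_1\le C\eta\big)\ge7/8 .
\end{equation}

The matrix $N$ has rank at most $r$. Expanding its columns in an Auerbach basis shows that one of the coordinate functionals $g$, which takes values in $[-1,1]$, gives a row vector $h=g^\top N$ with $\|h\|_1\ge\|N\|_1/r$. Also $|h(z)|\le2\|\bar P\|\mu'(z)$. Given the $z_i$, the variable $h\gamma$ is Cauchy with scale
\[
S=\frac1m\sum_i\frac{|h(z_i)|}{\mu'(z_i)} .
\]
The mean of $S$ is $\|h\|_1$, and its variance is at most $\|\bar P\|^2\eta^2/4$. By Chebyshev's inequality, $S\ge\|h\|_1-\|\bar P\|\eta$ with probability at least $3/4$. A Cauchy variable is at least its scale in absolute value with probability at least $1/2$. Hence, with probability at least $3/8$,
\[
\|N\gamma\|_1\ge|h\gamma|\ge\|N\|_1/r-\|\bar P\|\eta .
\]
This event meets the one in \eqref{eq:upper}, so $\|N\|_1\le C\eta$. Finally, $\|\bar Pp\|_1\le\|N\|_1+2\eta\|\bar P\|\le C\eta$.
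\end{proof}

\section{Perturbation results}\label{app:pencil}
We begin with a bound on the logarithmic derivative of a vector-valued polynomial.

\begin{lemma}\label{lem:poly}
Let $F$ be a polynomial of degree at most $k$ with coefficients in a real normed space. There is a set of at most $k(k+1)$ complex numbers such that every real $\theta$ at distance at least $\rho$ from this set satisfies $\|F'(\theta)\|\le k(k+1)\rho^{-1}\|F(\theta)\|$.
\end{lemma}

\begin{proof}
The coefficients of $F$ span at most $k+1$ dimensions. Let $\phi_i$ be the coordinates of $F$ in an Auerbach basis of this span. They are nonzero real polynomials of degree at most $k$, and we take the set of all their roots. At distance at least $\rho$ from the roots, $|\phi_i'|\le(k/\rho)|\phi_i|$. Since $|\phi_i|\le\|F\|$ and $\|F'\|\le\sum_i|\phi_i'|$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pencil}]
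\emph{Reduction to small matrices.} Let the columns of $U$ be an Auerbach basis, in the $\ell_1$ norm, of the sum of the column spaces of $M$ and $D$. Let the rows of $U^\sharp$ represent the coordinate functionals, so that $U^\sharp U=\Id$ and $U^\sharp$ has entries in $[-1,1]$. Define $V$ and $V^\sharp$ in the same way from the row spaces. Then
\[
M_\theta=UN_\theta V^\top,\qquad D=U\Delta V^\top,\qquad N_\theta=N_0+\theta\Delta,
\]
where $N_\theta$ has at most $2r$ rows and at most $2r$ columns.

Let $F_k(\theta)$ be the matrix of all $k\times k$ minors of $N_\theta$. It is a polynomial of degree at most $k$ in $\theta$. Its spectral norm is $s_1\cdots s_k$, where $s_1\ge s_2\ge\cdots$ are the singular values of $N_\theta$. Apply Lemma \ref{lem:poly} to every $F_k$, with the spectral norm and $\rho=\varsigma\delta'/(32r^3)$. There are at most $16r^3$ exceptional points in total, and $\theta$ falls within $\rho$ of one of them with probability at most $\delta'$. Fix any other $\theta$ and put $\lambda=8r^2/\rho$. For every $k$, the spectral norm of $F_k'(\theta)$ is then at most $\lambda s_1\cdots s_k$.

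\emph{Entries of $\Delta$.} Pass to the bases of singular vectors of $N_\theta$ at this fixed $\theta$. This multiplies each $F_k$ by constant orthogonal matrices. So every $k\times k$ minor still has derivative at most $\lambda s_1\cdots s_k$ in absolute value. We claim that in these bases
\begin{equation}\label{eq:entries}
|\Delta_{ab}|\le2\lambda\,s_{\min(a,b)}\qquad\text{for all }a,b .
\end{equation}
Let $\varrho$ be the rank of $N_\theta$, and let $k=\min(a,b)$.
\begin{itemize}
\item If $k>\varrho$, take the minor with rows $\{1,\dots,\varrho,a\}$ and columns $\{1,\dots,\varrho,b\}$. Its derivative is $s_1\cdots s_\varrho\Delta_{ab}$. Since $s_{\varrho+1}=0$, we get $\Delta_{ab}=0$.
\item If $k\le\varrho$ and $a\ne b$, take the minor with rows $\{1,\dots,k-1,a\}$ and columns $\{1,\dots,k-1,b\}$. Its derivative is $s_1\cdots s_{k-1}\Delta_{ab}$, so $|\Delta_{ab}|\le\lambda s_k$.
\item For $k\le\varrho$, the leading $k\times k$ minor has derivative $s_1\cdots s_k\sum_{i\le k}\Delta_{ii}/s_i$. So each of these partial sums is at most $\lambda$ in absolute value. Subtracting consecutive sums gives $|\Delta_{kk}|\le2\lambda s_k$.
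\end{itemize}
This proves \eqref{eq:entries}.

\emph{The two operators.} Define square matrices by $X'_{ab}=\Delta_{ab}/s_b$ for $a\ge b$ and $Y'_{ab}=\Delta_{ab}/s_a$ for $a<b$, where $0/0=0$ and all other entries are zero. By \eqref{eq:entries}, $\Delta=X'N_\theta+N_\theta Y'$, and both matrices have Frobenius norm at most $4r\lambda$. These statements remain true after rotating back to the original bases. The absolute values of the entries of each matrix therefore sum to at most $8r^2\lambda$. Put $X=UX'U^\sharp$ and $Y=VY'^\top V^\sharp$. Then $XM_\theta+M_\theta Y^\top=U\Delta V^\top=D$, and
\[
\|X\|+\|Y\|\le\sum_{a,b}|X'_{ab}|+\sum_{a,b}|Y'_{ab}|\le16r^2\lambda=\frac{2^{12}r^7}{\varsigma\delta'} .\qedhere
\]
\end{proof}

\end{document}
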